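# Fully Dynamic Spectral Sparsifiers of Optimal Size

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every $n$-vertex graph has a $(1\pm\varepsilon)$-spectral sparsifier with $O(n/\varepsilon^2)$ edges, but fast dynamic algorithms have so far maintained sparsifiers that are larger by logarithmic factors. We give a fully dynamic algorithm that maintains a sparsifier of the optimal size $O(n/\varepsilon^2)$ for any weighted undirected graph. Its amortized update time is quasi-polynomial in $\varepsilon^{-1}\log n$, that is, $2^{(\log\log n)^{O(1)}}$ for constant $\varepsilon$. The main ingredient is a local version of the Batson–Spielman–Srivastava theorem, which replaces the global barrier function by tests of radius $(\log\log n)^{O(1)}$.

A variant has polylogarithmic update time and, for constant $\varepsilon$, size $O(n\log^\alpha n)$ for any fixed $\alpha>0$. This is below the $n\log n$ limit of independent sampling.

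## 1 Introduction

A sparsifier replaces a graph by a reweighted subgraph that has few edges and nearly the same cuts [BK96] or, more strongly, nearly the same Laplacian energy [ST11]. For static graphs the right size is known. Independent sampling gives $O(n\log n/\varepsilon^2)$ edges [SS11]. Batson, Spielman and Srivastava [BSS12] removed the logarithm, and $\Omega(n/\varepsilon^2)$ edges are necessary when $\varepsilon\ge n^{-1/2}$ [ACK+16].

The dynamic theory has followed the sampling approach. Abraham et al. [ADK+16] maintain a graph sparsifier in polylogarithmic update time by repeatedly setting aside a small set of edges and keeping a random fraction of the rest. This scheme was carried over to undirected hypergraphs [GM25, KLP25] and, by Forster, Goranci and Momeni [FGM25], to directed hypergraphs. All of these sparsifiers exceed the static optimum by logarithmic factors. Part of this loss is inherent in sampling: with constant oversampling, a constant fraction of the vertices already get the wrong degree. The constructions that avoid the loss consult a global matrix at every step, which makes them hard to update.

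This raises the question of whether a dynamic sparsifier can be as small as the best static one. We answer it for ordinary weighted graphs, the basic case of this line of work.

**Theorem 1.1.** *Let $G$ be an undirected $n$-vertex graph with polynomially bounded weights, undergoing edge insertions and deletions by an oblivious adversary. There is a data structure that, with high probability, maintains a $(1\pm\varepsilon)$-spectral sparsifier of $G$ with $O(n/\varepsilon^2)$ edges in amortized update time*
$$\exp\big((\log(\varepsilon^{-1}\log n))^{O(1)}\big).$$

The size is optimal up to a constant factor, and the sparsifier is an explicitly maintained reweighted subgraph. To our knowledge, the best previous way to keep this size was to run a static algorithm on the sparsifier of [ADK+16] after every update, which takes $\widetilde O_\varepsilon(n)$ time.

The update time in Theorem 1.1 is larger than polylogarithmic. A slightly larger sparsifier removes this drawback.

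**Theorem 1.2.** *In the same setting, for every constant $\alpha\in(0,1)$, a $(1\pm\varepsilon)$-spectral sparsifier with $O(n\varepsilon^{-2}\log^\alpha n\,\log(2/\varepsilon))$ edges can be maintained with high probability in amortized update time $(\varepsilon^{-1}\log n)^{O(1/\alpha)}$.*

Theorem 1.2 is proved in Appendix A. We do not achieve optimal size and polylogarithmic time simultaneously. Our proofs also use that the energy is a quadratic form, so they do not cover the nonlinear hypergraph energies of [FGM25].

### 1.1 Related Work

**Static Algorithms.** Faster constructions of linear-size sparsifiers appear in [ALO15, LS17, JRT24, Vau26]. Reis and Rothvoss [RR20] obtained them from a random walk on the edge weights, in the style of Lovett and Meka [LM15]. We use such a walk too. For hypergraphs, see [OST23, LZ26].

**Dynamic Algorithms.** Sparsifiers against an adaptive adversary were introduced in [BBG+22] and recently reached accuracy $1\pm\varepsilon$ [ASR26]. Zhao [Zha25] treats directed graphs. These sparsifiers also carry logarithmic factors in their size. We borrow the use of expander pruning from [BBG+22], and the technique of storing and repairing short random walks from [DGGP19, PSYZ26].

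**Local Algorithms.** Bilu and Linial [BL06] and Mohanty, O'Donnell and Paredes [MOP20] bound the norm of a randomly signed adjacency matrix through local conditions. Bansal, Svensson and Trevisan [BST19] use the Local Lemma to construct additive sparsifiers. Freezing variables near dangerous events, and counting the resulting components, is due to Beck [Bec91]. The principle that delocalization removes the logarithm from matrix concentration underlies [BBvH23].

**Online Algorithms.** For insertions only, see [GKP+26], whose sparsifier also has polylogarithmic overhead.

### 1.2 Technical Overview

We first apply [ADK+16], so only a polylogarithmic factor remains to be removed. Using expanders and short random walks, we then represent the graph by a matrix with one row per edge and $O(n)$ columns. Each row and column has polylogarithmically many nonzero entries, and a deletion changes few rows. It remains to sparsify the rows by a *local* rule.

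Consider one halving round, with row vectors $v_e$ of squared length at most $\delta$. Each coefficient $s_e$ performs a random walk in $[-1,1]$, and row $e$ is discarded if $s_e$ reaches $-1$. The error matrix is $M=\sum_e s_ev_ev_e^\top$. An unrestricted walk can give $\|M\|\approx\sqrt{\delta\log n}$, and we need $O(\sqrt\delta)$. We use three ideas.

1. **Local bounds imply a global bound.** Let a row move only while $M$ has norm $O(\sqrt\delta)$ on the ball of radius $O(\log\log n)$ around it. Then every moving row is nearly orthogonal to the large eigenvectors of $M$. A trace computation gives $\|M\|=O(\sqrt\delta)$ (Lemma 3.2).

2. **Few balls are bad.** A ball is large enough that an unrestricted walk could violate its bound almost surely. We therefore add a second test, derived from a barrier function truncated to a polynomial of low degree. It stops a small fraction of the rows and makes bad balls very rare (Lemma 3.3).

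3. **Changes do not spread far.** The walk has polylogarithmically many steps, so a change could in principle travel across the whole matrix. We group the steps into $(\log\log n)^{O(1)}$ epochs and evaluate the second test only when an epoch starts. Within an epoch, a change travels only through rare large deviations, and these form small components (Lemma 3.6).

## 2 Preliminaries

**Graphs.** The energy of $x\in\mathbb R^V$ in $G=(V,E,w)$ is $Q_G(x)=\sum_{e=ab}w_e(x_a-x_b)^2$. A reweighted subgraph $H$ is a $(1\pm\varepsilon)$-spectral sparsifier of $G$ if $|Q_H(x)-Q_G(x)|\le\varepsilon Q_G(x)$ for all $x$.

The input graph is simple and starts empty. It has weights in $[1,n^{O(1)}]$ and receives $n^{O(1)}$ updates, fixed in advance. We assume $1/n\le\varepsilon\le1/2$, since for smaller $\varepsilon$ we can output $G$ itself. Real arithmetic and random draws have unit cost. "With high probability" (w.h.p.) means with probability $1-n^{-c}$ for any desired constant $c$. We write $\operatorname{plog}$ for any quantity bounded by $(\varepsilon^{-1}\log n)^{O(1)}$.

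**Fact 2.1** ([ADK+16]). *W.h.p., one can maintain a $(1\pm\varepsilon)$-spectral sparsifier with $n\cdot\operatorname{plog}$ edges and polynomially bounded weight ratio in amortized update time $\operatorname{plog}$.*

**Expanders.** An unweighted graph is a $\phi$-expander if its conductance is at least $\phi$. By Cheeger's inequality, the nonzero eigenvalues of its Laplacian are then at least $\phi^2/2$.

**Fact 2.2** ([SW19]). *(i) In time $O(m\phi^{-1}\log^4m)$ one can, with high probability in $m$, partition the vertices of an $m$-edge graph into induced $\phi$-expanders with $O(\phi m\log^3m)$ edges between them.*

*(ii) For a $\phi$-expander with $m$ edges undergoing $k\le\phi m/10$ edge deletions, one can deterministically maintain a growing set of pruned vertices, of volume at most $8k/\phi$, whose complement induces a $\phi/6$-expander. The total time is $O(k\phi^{-2}\log m)$.*

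**Matrices.** We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_p$ for the Schatten norm, and $|M|=(M^2)^{1/2}$. The principal submatrix of $M$ on $B$ is $M[B]$.

For symmetric $M$ and $X$, expand $\operatorname{tr}(M+X)^{2b}$ by degree in $X$. By Hölder's inequality, the part of degree $j$ has absolute value at most
$$(2b)^j\,\|M\|_{2b}^{2b-j}\,\|X\|_{2b}^j. \tag{1}$$
The part of degree two is $b\sum_{i+j=2b-2}\operatorname{tr}(M^iXM^jX)$. Suppose that $X=\sum_e\xi_ev_ev_e^\top$, where the $\xi_e$ are uncorrelated with mean zero. Then the part of degree one has mean zero, and the part of degree two has mean at most
$$b\sum_e\mathbb E[\xi_e^2]\sum_{i+j=2b-2}a_i(e)\,a_j(e),\qquad\text{where } a_i(e)=v_e^\top|M|^iv_e. \tag{2}$$
The $a_i(e)$ are the moments of a positive measure on $[0,\infty)$, so they are log-convex in $i$. If $\sum_ev_ev_e^\top\preceq I$, then $\sum_ea_i(e)\le\operatorname{tr}|M|^i$.

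**Concentration Bounds** [Tro12]. For symmetric $H,A_e$ and independent uniform signs $\sigma_e$,
$$\mathbb E\operatorname{tr}\exp\Big(H+\sum_e\sigma_eA_e\Big)\le\operatorname{tr}\exp\Big(H+\tfrac12\sum_eA_e^2\Big). \tag{3}$$
We also use the matrix Bernstein inequality. Let $S_i$ be independent mean-zero $N\times N$ matrices with $\|S_i\|\le\mu$, such that $\|\sum\mathbb ES_iS_i^\top\|$ and $\|\sum\mathbb ES_i^\top S_i\|$ are at most $\nu$. Then $\Pr[\|\sum S_i\|\ge t]\le2N\exp(-t^2/(2\nu+2\mu t/3))$.

## 3 Dynamic Spectral Sparsification

Section 3.1 gives a local static algorithm for sparse matrices. Section 3.2 makes it dynamic and applies it to graphs.

### 3.1 The Static Algorithm

Fix $N\le n^{O(1)}$, $\rho\ge2$, and $\lambda$ with $\max\{4,\rho,1/\varepsilon,\log n\}\le\lambda\le n^{O(1)}$. An $m\times N$ matrix $U$ with rows $u_e$ is *admissible* if:

- $m\le\rho N$ and $U^\top U\preceq I$;
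- every row and every column has at most $\lambda$ nonzero entries.

Two rows are adjacent if their supports meet, and distances between rows refer to this adjacency. At most $\lambda^{2t}$ rows lie within distance $t$ of a given row.

For a radius $d$, let $B(e)$ be the union of the supports of the rows within distance $d$ of $e$. Then $|B(e)|\le\lambda^{2d+1}$, and each column lies in at most $\lambda^{2d+1}$ of these sets.

One round receives vectors $v_e$ that are multiples of the $u_e$ and satisfy $\sum_ev_ev_e^\top\preceq I$, together with a parameter $\delta\in[\lambda^{-O(1)},1]$. Let $q=\Theta(\log n)$ be a sufficiently large integer, and set
$$d=\lceil\log_2q\rceil,\qquad R=(d+1)\lceil\log_2\lambda\rceil,\qquad h=\frac1{64R^6},\qquad\eta=\frac{h}{\lceil q^2\delta^{-3/2}\rceil}.$$

> **Algorithm 1: Halve$(v,\delta)$**
>
> Set $s\gets0$. Throughout, $M$ denotes $\sum_es_ev_ev_e^\top$.
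>
> For each *epoch* $t=0,\dots,4/h^2-1$:
>
> 1. Set $M_t\gets M$ and $z_t\gets4\sqrt\delta\,(1+h^2)^t$.
> 2. Call a row $e$ with $v_e\ne0$ *open* if it passes both tests below, and *closed* otherwise.
>    - (a) $\sum_{b=0}^R\|(M_t/z_t)^bv_e\|^2\le\delta$.
>    - (b) $\|M_t[B(e)]\|\le2z_t$.
> 3. Perform $h^2/\eta^2$ *ticks*. In a tick, row $e$ *moves* if it is open, has $|s_e|<1$, and passes the test
>    - (c) $\|(M-M_t)[B(e)]\|\le z_0$.
>
>    All moving rows simultaneously add $\pm\eta$ to $s_e$, with independent uniform signs.
>
> Return $s$.

Since $1/\eta$ is an integer, $s$ stays in $[-1,1]^m$. There are $4/\eta^2=\lambda^{O(1)}$ ticks in total, and $z_t\le e^4z_0$. By (a), every moving row has $\|v_e\|^2\le\delta$.

A row is *hot* in an epoch if it fails (c) at some tick of that epoch. The matrix in (c) depends only on the rows within distance $d+1$ of $e$. Our first lemma describes a single epoch.

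**Lemma 3.1.** *Condition on the state at the start of an epoch.*

*(i) The total change $X$ of $M$ in the epoch satisfies $\mathbb E\operatorname{tr}X^{2b}\le N(2bh^2\delta)^b$ for every integer $b\ge1$.*

*(ii) Any $k$ rows at pairwise distance more than $2d+2$ are all hot with probability at most $p^k$, where $p=2\lambda^{2d+1}\exp(-z_0^2/(2h^2\delta))$.*

*Proof.* Let $X_\tau$ be the change after $\tau$ ticks. Fix a set $B$ of columns and $\beta>0$. The matrices $A_e=(v_ev_e^\top)[B]$ of the moving rows satisfy $\sum A_e^2\preceq\delta I$. Hence, by (3),
$$Y_\tau(B)=e^{-\beta^2\eta^2\delta\tau/2}\operatorname{tr}\cosh(\beta X_\tau[B])$$
is a nonnegative supermartingale with initial value $|B|$.

*Moments:* Take all columns and $\beta^2=2b/(h^2\delta)$. Since $x^{2b}\le2(2b/(e\beta))^{2b}\cosh(\beta x)$, we get $\mathbb E\operatorname{tr}X^{2b}\le2e^{-b}N(2bh^2\delta)^b$. This proves (i).

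*Hot rows:* Take $\beta=z_0/(h^2\delta)$. For each of the $k$ rows $e$, stop $Y_\tau(B(e))$ when $e$ first fails (c). At that moment its value is at least $\frac12\exp(z_0^2/(2h^2\delta))$. In each tick the $k$ processes use disjoint sets of signs, so their product is a supermartingale. Markov's inequality gives (ii). ∎

Our parameters give $p\le\lambda^{-100(d+1)}$. The next lemma turns local norm bounds into a global one.

**Lemma 3.2.** *Let $q\ge2d+1$ and $\theta\ge4\sqrt\delta$. Suppose that, in every tick, every moving row satisfies $\|M[B(e)]\|\le\theta$. Then at the end of the round, w.h.p., $\|M\|=O(q^{1/(2d)}\theta)$.*

*Proof.* Put $y=2q^{1/(2d)}\theta$ and $F=\operatorname{tr}M^{2q}+Ny^{2q}$. For $0\le i\le2q$ we have $\operatorname{tr}|M|^i\le F/y^{2q-i}$. We bound the expected growth of $F$ in one tick.

*Terms of degree two:* Let $e$ be a moving row. The vectors $v_e,Mv_e,\dots,M^dv_e$ are supported on $B(e)$, so
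$$a_{2d}(e)=\|M^dv_e\|^2\le\theta^{2d}\|v_e\|^2.$$
Jensen's inequality then gives $a_j(e)\le\delta\theta^j$ for all $j\le2d$. For $2d\le j\le q-1$, log-convexity gives $a_ja_{2q-2-j}\le a_{2d}\,a_{2q-2-2d}$. Therefore
$$\sum_{i+j=2q-2}a_i(e)a_j(e)\le2\delta\Big(\sum_{j<2d}\theta^ja_{2q-2-j}(e)+q\,\theta^{2d}a_{2q-2-2d}(e)\Big).$$
Summing over the moving rows, we see that (2) is at most
$$\frac{2q\eta^2\delta F}{y^2}\Big(\sum_{j\ge0}(\theta/y)^j+q(\theta/y)^{2d}\Big)\le\frac{6q\eta^2\delta F}{y^2}\le\frac{q\eta^2F}2.$$

*Terms of higher degree:* The change of $M$ in a tick has operator norm at most $\eta$. Its Schatten $2q$-norm is therefore at most $(\eta/y)F^{1/(2q)}$. By (1), the terms of degree at least three total at most
$$F\sum_{j\ge3}(2q\eta/y)^j\le16F(q\eta/y)^3\le q\eta^2F/2,$$
where we used $\eta\le\delta^{3/2}/q^2$ and $y\ge8\sqrt\delta$.

*High probability claim:* Each tick multiplies $\mathbb EF$ by at most $1+q\eta^2$. After $4/\eta^2$ ticks, $\mathbb EF\le e^{4q}Ny^{2q}$. Hence $\Pr[\|M\|\ge e^3y]\le Ne^{-2q}$. ∎

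It remains to show that few rows are closed. For this we use the truncated barrier
$$\Phi_t=\sum_{b=1}^R\operatorname{tr}(M_t/z_t)^{2b}.$$

**Lemma 3.3.** *For every epoch $t$, $\mathbb E\Phi_t\le4N$. The expected number of rows that are closed or hot in the epoch is at most $10N/\delta$.*

*Proof.* Condition on the start of epoch $t$. In this proof, $M$ denotes $M_t/z_t$, and $X$ denotes the change during the epoch divided by $z_t$. Write
$$m_b=\operatorname{tr}M^{2b},\qquad\Psi=\sum_{b=1}^Rb\,m_b.$$
We have $X=\sum_e\xi_ev_ev_e^\top$, where the sum is over the open rows. The $\xi_e$ are sums of orthogonal martingale increments. Thus they are uncorrelated with mean zero, and $\mathbb E\xi_e^2\le h^2/(16\delta)$.

*Terms of degree two:* Since $2a_{2b+1}\le a_{2b}+a_{2b+2}$, test (a) gives $\sum_{j\le2R}a_j(e)\le2\delta$ for every open row. By symmetry in $i$ and $j$,
$$\sum_{b=1}^Rb\sum_{i+j=2b-2}a_ia_j\le\sum_{i+j\le2R-2}(i+1)a_ia_j\le2\delta\sum_{i\le2R-2}(i+1)a_i.$$
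Moreover, $2\operatorname{tr}|M|^{2b+1}\le m_b+m_{b+1}$ implies
$$\sum_{i\le2R-2}(i+1)\operatorname{tr}|M|^i\le\sum_{b=0}^{R-1}(4b+2)m_b\le6(N+\Psi).$$
So the bounds (2), summed over $b\le R$, total at most $\frac34h^2(N+\Psi)$.

*Terms of higher degree:* Put $\omega=h\sqrt R$. Lemma 3.1(i) gives $\mathbb E\operatorname{tr}(X/\omega)^{2b}\le N$ for $b\le R$. Also,
$$\|M\|_{2b}^{2b-j}\|X\|_{2b}^j\le\omega^j\big(m_b+\operatorname{tr}(X/\omega)^{2b}\big).$$
By (1), the terms of degree at least three have expected total at most
$$\sum_{b=1}^R2(2R\omega)^3(m_b+N)\le16R^{11/2}h^3(N+\Psi)\le\tfrac14h^2(N+\Psi).$$

*Moving the barrier:* Replacing $z_t$ by $z_{t+1}$ multiplies the $b$-th term by $(1+h^2)^{-2b}\le1-bh^2$. Hence the conditional expectation of $\Phi_{t+1}$ is at most
$$\Phi_t-h^2\Psi+h^2(N+\Psi)=\Phi_t+h^2N.$$
Since $\Phi_0=0$ and there are $4/h^2$ epochs, $\mathbb E\Phi_t\le4N$.

*Counting rows:* The left-hand sides of (a) sum to at most $N+\Phi_t$. So in expectation at most $5N/\delta$ rows fail (a).

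If $e$ fails (b), then some unit vector $x$ supported on $B(e)$ has $|x^\top Mx|>2$. By Jensen's inequality $x^\top M^{2R}x>4^R$, so $\operatorname{tr}(M^{2R}[B(e)])>4^R$. Each column lies in at most $\lambda^{2d+1}\le4^R$ sets $B(e)$. Hence at most $m_R\le\Phi_t$ rows fail (b).

Finally, the expected number of hot rows is at most $pm\le N$. ∎

**Lemma 3.4.** *W.h.p., Algorithm 1 ends with $\|M\|=O(\sqrt\delta)$. If $A$ of the vectors $v_e$ are nonzero, then the expected number of these that end with $s_e\ne-1$ is at most $5A/8+5N/\delta$.*

*Proof.* *Approximation guarantee:* Tests (b) and (c) give the hypothesis of Lemma 3.2 with $\theta=3e^4z_0$, and $q^{1/(2d)}\le\sqrt2$.

*Size:* For each row, $\eta^2$ times its expected number of moves equals $\mathbb Es_e^2\le1$. Let $A'$ be the number of nonzero vectors that end with $|s_e|<1$. Such a row moves in every tick of every epoch in which it is neither closed nor hot. By Lemma 3.3,
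$$A\ge4\,\mathbb EA'-40N/\delta.$$
Flipping all signs negates $s$ and leaves every test unchanged. So the expected number of rows ending at $-1$ is $(A-\mathbb EA')/2\ge3A/8-5N/\delta$. ∎

We now iterate the round. Let $J=\lceil\log_{4/3}\rho\rceil$ and $\delta_j=c\,\varepsilon^2(3/4)^{J-j}$, for a small constant $c>0$.

> **Algorithm 2: Sparsify-Rows$(U,\varepsilon)$**
>
> Set $\kappa_e\gets1$ if $u_e\ne0$, and $\kappa_e\gets0$ otherwise.
>
> For $j=0,\dots,J-1$:
>
> 1. Set $s\gets\text{Halve}\big((\sqrt{\kappa_e/2}\,u_e)_e,\ \delta_j\big)$.
> 2. Set $\kappa_e\gets(1+s_e)\kappa_e$ for all $e$.
>
> Return $\kappa$.

**Lemma 3.5.** *For admissible $U$, Algorithm 2 returns multipliers $0\le\kappa_e\le2\rho^3$. The expected number of nonzero multipliers is $O(N/\varepsilon^2)$, and w.h.p. $\|\sum_e(\kappa_e-1)u_eu_e^\top\|\le\varepsilon$.*

*Proof.* Clearly $\kappa_e\le2^J\le2\rho^3$.

*Approximation guarantee:* By Lemma 3.4, round $j$ changes $\sum_e\kappa_eu_eu_e^\top$ by $O(\sqrt{\delta_j})$ in norm. For small $c$ these errors sum to at most $\varepsilon$. By induction, $\sum_e\kappa_eu_eu_e^\top\preceq2I$ before each round w.h.p., so the input to Algorithm 1 is valid.

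*Size:* Let $A_j$ be the expected number of nonzero multipliers before round $j$. Then $A_0\le\rho N\le N/\delta_0$. Allowing for the small probability of an invalid input, Lemma 3.4 gives $A_{j+1}\le5A_j/8+6N/\delta_j$. By induction, $A_j\le48N/\delta_j$. ∎

### 3.2 The Dynamic Algorithm

We first maintain Algorithm 2 while rows are replaced. We then construct a suitable matrix for a graph undergoing deletions, and finally allow insertions.

#### 3.2.1 Dynamic Row Sparsifier

We draw one sign for every row and every tick in advance, and never redraw it. The data structure stores the entire execution of Algorithm 2 on the current matrix with these signs.

**Lemma 3.6.** *Let $U$ undergo $n^{O(1)}$ batches of row replacements, chosen independently of the signs, and let it be admissible initially and after each batch. There is $\Gamma=\exp((\log\lambda)^{O(1)})$ such that, w.h.p., the output of Algorithm 2 can be initialized in time $N\Gamma$ and updated in time $k\Gamma$ after a batch of $k$ replacements.*

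*Proof.* Test (a) depends only on the rows within distance $R$, and tests (b) and (c) only on those within distance $d+1\le R$. The norm bounds are checked by Gaussian elimination. Thus every test takes time $\lambda^{O(R)}$, which gives the initialization bound.

Consider the old and the new execution for one batch. Give each row the union of its old and new supports, and measure distances accordingly. A ball of radius $t$ then contains at most $\lambda^{3t}$ rows. Call two rows *close* if their distance is at most $2d+2$.

*Hot components are small:* Fix an epoch, and consider the rows that are hot in at least one of the two executions. Suppose that a set of these rows is connected under closeness and has more than $k'\lambda^{6d+6}$ elements.

From this set we can greedily choose $k'$ rows, no two of them close, each after the first within distance $4d+4$ of an earlier one. Indeed, while the set has a row that is close to no chosen row, connectivity provides such a row within distance $4d+4$ of a chosen one.

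A graph of maximum degree $\Delta$ on $m$ vertices has at most $m(e\Delta)^{k'}$ connected sets of size $k'$. So there are at most $m(e\lambda^{12d+12})^{k'}$ possible choices. At least half of the chosen rows are hot in the same execution. By Lemma 3.1(ii), the probability that such a choice exists while the inputs to the round are valid is at most
$$m(e\lambda^{12d+12})^{k'}\cdot2^{k'+1}p^{k'/2}\le2m\,2^{-k'}.$$
Take $k'=\Theta(\log n)$. W.h.p., for all batches and epochs, every hot component has $\lambda^{O(d)}$ rows.

*Repairing one epoch:* Let $D_0$ contain all rows whose state $(u_e,\kappa_e,s_e)$ at the start of the epoch differs between the two executions. Let $D_1$ be the set of rows within distance $R$ of $D_0$. Outside $D_1$, the set $B(e)$ and the outcomes of (a) and (b) are unchanged.

Start with $D=D_1$ and process the ticks in order. At each tick, recompute the decision to move for all rows within distance $d+1$ of $D$. Add to $D$ every row whose decision has changed, and update the stored values of the rows in $D$.

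By induction, rows outside $D$ have identical histories in the two executions. A decision can therefore change only within distance $d+1$ of $D$, so the repair is correct. When a row joins $D$, it fails (c) in exactly one execution, so it is hot and close to $D$. Hence $D\setminus D_1$ lies in hot components that contain a row close to $D_1$. The final size of $D$ and the repair time are thus both at most $|D_0|\lambda^{O(R)}$.

*Update time:* The final set $D$ serves as $D_0$ for the next epoch, also across rounds. There are $4J/h^2$ epochs in total, so the batch costs $k\lambda^{O(RJ/h^2)}$. Since $R$, $J$ and $1/h$ are all $(\log\lambda)^{O(1)}$, the lemma follows. ∎

#### 3.2.2 Decremental Spectral Sparsifier

We now represent a graph by an admissible matrix. A small set $K$ of *kept* edges is left out of the matrix and goes into the sparsifier unchanged.

**Lemma 3.7.** *Let $G$ have $n$ vertices, at most $nL$ edges and polynomially bounded weight ratio, where $L\ge2$ is an integer. Let $\zeta\in(0,1)$, and suppose that $L$ and $1/\zeta$ are $\operatorname{plog}$. Under oblivious edge deletions, one can maintain a set $K\subseteq E$ and a matrix $U$, with one row per initial edge and $N=18n$ columns, such that the following hold w.h.p.*

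1. *$U$ is admissible with $\rho=L$ and $\lambda=\operatorname{plog}$. The rows of kept and deleted edges are zero.*
2. *For every $x\in\mathbb R^V$ there is $f\in\mathbb R^N$ with $\|f\|^2\le36\,Q_G(x)$ and*
$$\sum_{e=ab\in E\setminus K}\big(\sqrt{w_e}(x_a-x_b)-\langle u_e,f\rangle\big)^2\le\zeta^2Q_G(x).$$
3. *Initialization takes time $n\cdot\operatorname{plog}$ and keeps at most $n$ edges. For the first $k$ deletions, the time, the number of newly kept edges and the number of row replacements are all at most $k\cdot\operatorname{plog}$.*

*Proof.* Split each vertex into copies of degree at most $L$. This leaves $n'\le3n$ vertices. Every $x$ lifts to the copies with the same energy, so we may work in the split graph. Scale the smallest weight to $1$.

*Weight classes:* Choose an integer $I=O(\log n)$ such that all weights are below $2^I$. Put $W=2I^3L^3/\zeta^2$. For $0\le i<I$, class $i$ consists of the edges with weight in $[W^i,W^{i+1})$. We contract much heavier edges, adapting a standard technique [BK96].

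For each $i$, take a spanning forest of the edges of class at least $i+2$. Repeatedly cut off a minimal rooted subtree with at least $I$ vertices. This partitions the vertices into subtrees, called *pieces*, with at most $IL$ vertices each. Let $c_i$ be the number of components formed by the edges of class at least $i$. There are at most $c_{i+2}+n'/I$ pieces.

Form a multigraph from the edges of class $i$ by contracting these pieces, dividing the weights by $W^i$, and discarding loops. The discarded loops get zero rows and are not kept. The multigraph has at least $c_i$ components, so a spanning forest of it has at most $c_{i+2}-c_i+n'/I$ edges.

Let $\widehat G$ be the disjoint union of these multigraphs, with isolated vertices omitted. Summing over $i$, its spanning forests have at most $3n'$ edges, so it has at most $6n'\le N$ vertices. These vertices index the columns of $U$, padded with zero columns. The weights $\widehat w_e$ of $\widehat G$ lie in $[1,W)$, and its degrees are at most $D=IL^2$.

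*Expanders:* Apply Fact 2.2(i) to the simple graph underlying $\widehat G$, padded with $n$ isolated edges. Use $\phi=1/(CDL\log^3n)$ for a large constant $C$. Keep all edges between clusters, of which there are at most $n$, counting multiplicities. A kept edge is always removed from $\widehat G$.

When an edge is deleted from $G$, we do the following.

- If it is a tree edge of a piece for class $i$, keep all edges of class $i$ that touch this piece, including loops. This keeps at most $ID$ edges over all classes.
- Remove the deleted edge from $\widehat G$ if it is there. For each edge removed by these two steps, keep its parallel copies and report its deletion to its cluster, unless it has already been pruned.
- Run Fact 2.2(ii) in each cluster and keep all edges at pruned vertices. If a cluster exceeds its deletion budget, keep all its edges.

A reported deletion accounts for $O(D/\phi)$ kept edges in the amortized sense. At all times, every component of $\widehat G$ that has an edge is a $\phi/6$-expander as a simple graph.

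*The matrix:* Put $\Delta=2DW$. Define $\nabla$ by $(\nabla x)_e=\sqrt{\widehat w_e/\Delta}\,(x_a-x_b)$ for the current edges $e=ab$ of $\widehat G$, with all other rows zero. Then $A=I-\nabla^\top\nabla$ is a symmetric stochastic matrix. Its eigenvalues other than $1$ lie in $[0,1-\gamma]$, where $\gamma=\phi^2/(72\Delta)$.

Write $(1-a)^{-1/2}=\sum_t b_ta^t$, where $1=b_0\ge b_1\ge\dots>0$. Put
$$\ell=\lceil2/\gamma\rceil,\qquad Z=\sum_{t<\ell}b_tA^t.$$
The tail of the series is at most $a^\ell(1-a)^{-1/2}$. Hence $\nabla Z$ has the same range as $\nabla$, and its nonzero singular values lie in $[1-e^{-2},1]$.

From every vertex $v$, run $S=\lceil C\ell^2\log n\rceil$ independent walks $(v_0,\dots,v_{\ell-1})$ with transition matrix $A$. A walk defines the vector $o=\sum_tb_t\mathbf 1_{v_t}$. Let column $v$ of $\widetilde Z$ be the average of these vectors, so that $\mathbb E\widetilde Z=Z$. Define $U=\frac12\nabla\widetilde Z$.

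Each step of a walk uses a stored uniform number in $[0,\Delta)$. At each vertex, the initial incident edges own disjoint intervals of lengths $\widehat w_e$. The walk crosses the selected edge if that edge is still present, and otherwise stays in place. After edges are removed, we rerun the affected walks with the same numbers. The evolution of $\widehat G$ is independent of these numbers, so the walks have the correct distribution at every time.

*Admissibility:* We have $\|o\|_1\le\ell$ and $oo^\top\preceq\ell\operatorname{diag}(o)$. Since $A$ is doubly stochastic, summing $\mathbb Eo$ over all start vertices gives a vector with entries at most $\ell$. Matrix Bernstein thus applies to $\widetilde Z-Z$ with $\mu=2\ell/S$ and $\nu=\ell^2/S$. It gives $\|\widetilde Z-Z\|\le1/10$ w.h.p.

Since $\|\nabla\|\le1$, it follows that $\|U\|\le1$, and that $\|U^\top y\|\ge\|y\|/3$ for every $y$ in the range of $\nabla$. The range of $U$ is contained in that of $\nabla$. Hence every such $y$ equals $Uf$ for some $f$ with $\|f\|\le3\|y\|$.

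By a Chernoff bound, w.h.p. at most $2S\ell$ walks visit any given vertex. Rows of $U$ therefore have at most $4S\ell$ nonzero entries, and columns have at most $S\ell D$. This proves item 1.

*Approximation guarantee:* Fix $x$. For $e=ab\in E\setminus K$, let $y_e=\sqrt{w_e}(x_a-x_b)$. Define $\widehat y_e$ in the same way, but replace $a$ and $b$ by the roots of their pieces for the class of $e$. Set all other coordinates of $y$ and $\widehat y$ to zero. The vector $\widehat y$ lies in the range of $\nabla$.

If $e$ has class $i$, the trees of both pieces are still present in $G$. For a vertex $a$ in such a piece $P$, Cauchy–Schwarz gives
$$(x_a-x_{\mathrm{root}})^2\le IL\cdot Q_P(x)/W^{i+2},$$
where $Q_P$ is the energy of the tree of $P$. Each piece contains at most $IL^2$ edge endpoints, and the pieces for one class are disjoint. Summing over the $I$ classes gives
$$\|y-\widehat y\|^2\le\frac{2I^3L^3}W\,Q_G(x)=\zeta^2Q_G(x).$$
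In particular $\|\widehat y\|\le2\sqrt{Q_G(x)}$. Writing $\widehat y=Uf$ as above proves item 2.

*Update time:* Removing an edge from $\widehat G$ affects at most $2S\ell$ walks. Rerunning a walk changes at most $2\ell D$ rows. All parameters are $\operatorname{plog}$, so item 3 follows from this and Fact 2.2. ∎

**Lemma 3.8.** *Apply Lemma 3.7 with $\zeta=\varepsilon/(6L^3)$, and maintain $\kappa$ for its matrix by Lemma 3.6. Give each edge $e\in K$ weight $w_e$, and every other edge weight $\kappa_ew_e$. W.h.p., the resulting graph $H$ is a $(1\pm37\varepsilon)$-spectral sparsifier of $G$ at all times.*

*Proof.* The matrices $U$ are independent of the signs, so Lemma 3.5 applies at every time. Fix $x$, and let $y$, $f$ and $\widehat y=Uf$ be as above. Then
$$|Q_H(x)-Q_G(x)|\le\Big|\sum_e(\kappa_e-1)\widehat y_e^{\,2}\Big|+2L^3\,\|y-\widehat y\|\,\|y+\widehat y\|.$$
The first term is at most $\varepsilon\|f\|^2\le36\varepsilon Q_G(x)$. The second is at most $6L^3\zeta Q_G(x)=\varepsilon Q_G(x)$. ∎

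#### 3.2.3 Fully Dynamic Spectral Sparsifier

*Proof of Theorem 1.1.* Use Fact 2.1 to maintain a sparsifier $G'$ of the input with at most $nL$ edges, where $L=\operatorname{plog}$. An input update causes $\operatorname{plog}$ updates to $G'$ in the amortized sense, counting a weight change as a deletion and an insertion. These updates are independent of all randomness used below.

By Lemmas 3.6 and 3.7, there is $\Gamma'=\exp((\log(\varepsilon^{-1}\log n))^{O(1)})$ with the following property. W.h.p., the structure of Lemma 3.8 is initialized in time $n\Gamma'$, and its first $k$ deletions take time at most $k\Gamma'$ and change at most $k\Gamma'$ output edges.

We work in phases of $\lfloor n/\Gamma'\rfloor$ updates to $G'$, and the next update starts a new phase. At the start of a phase, we initialize the structure on the current $G'$. We redraw the signs until the number of nonzero multipliers is at most twice the bound on its expectation in Lemma 3.5. During the phase, deletions of initial edges are passed to the structure. Inserted edges go directly into the output and are removed from it when they are deleted.

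*Correctness:* Energies add over disjoint sets of edges. By Lemma 3.8, the output is a $(1\pm37\varepsilon)$-spectral sparsifier of $G'$, and hence a $(1\pm O(\varepsilon))$-spectral sparsifier of the input. Rescaling $\varepsilon$ gives the stated accuracy.

*Size:* A phase starts with $O(n/\varepsilon^2)$ output edges. At most $O(n)$ output edges change during the phase.

*High probability claim:* By Markov's inequality, each draw of the signs is accepted with probability at least $1/2$. So $O(\log n)$ draws suffice w.h.p. The updates of a phase do not depend on the signs. We may therefore take a union bound over all phases, draws and times.

*Update time:* A phase takes time $O(n\Gamma'\log n)$, which we charge to $\lfloor n/\Gamma'\rfloor+1$ updates of $G'$. The amortized time per input update is thus $\Gamma'^2\cdot\operatorname{plog}$. ∎

## A Spectral Sparsification in Polylogarithmic Update Time

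For Theorem 1.2 we use balls of constant radius and drop the barrier. Set $d=\lceil2/\alpha\rceil$, take $q=\Theta(\log n)$ with $q\ge2d+1$, and modify Algorithm 1 as follows.

- A round consists of one epoch, with $h=2$ and $\eta=1/\lceil q^2\delta^{-3/2}\rceil$.
- A row is open if $0<\|v_e\|^2\le\delta$.
- The threshold in (c) is $z_0=C\sqrt{\delta d\log\lambda}$, for a large constant $C$.

In Algorithm 2, use
$$\delta_j=\frac{c\,\varepsilon^2(3/4)^{J-j}}{q^{1/d}\,d\log\lambda}.$$

**Lemma A.1.** *For the modified algorithm, Lemma 3.5 holds with size $O(N\varepsilon^{-2}q^{1/d}d\log\lambda)$, and Lemma 3.6 holds with $\Gamma=\lambda^{O(d)}$.*

*Proof.* Moving rows still have $\|v_e\|^2\le\delta$, and a round still has $4/\eta^2$ ticks with $\eta\le\delta^{3/2}/q^2$. So the proofs of Lemmas 3.1 and 3.2 apply unchanged. For large $C$ we have $Jp\le\lambda^{-100(d+1)}$.

*Approximation guarantee:* By Lemma 3.2 with $\theta=z_0$, round $j$ has error $O(q^{1/(2d)}\sqrt{\delta_jd\log\lambda})$ w.h.p. For small $c$ these errors sum to at most $\varepsilon$.

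*Size:* At most $N/\delta$ rows are closed, because $\sum_e\|v_e\|^2\le N$. In expectation at most $pm\le N$ rows are hot. The size arguments of Lemmas 3.4 and 3.5 therefore apply and give $O(N/\delta_J)$.

*Update time:* Now call a row hot if it is hot in any round. Consider $k$ rows at pairwise distance more than $2d+2$. Choose for each of them a round in which it is hot, and apply Lemma 3.1(ii) round by round. All $k$ rows are hot, with valid inputs in all rounds, with probability at most $(Jp)^k$. As in Lemma 3.6, every hot component then has $\lambda^{O(d)}$ rows w.h.p.

Run the repair procedure of that lemma once, over all ticks of all rounds. Start from the rows within distance $d+1$ of the replaced rows. Whether a row is open depends only on its own state. Hence a row can join $D$ only if it is hot and close to $D$. The repair takes time $\lambda^{O(d)}$ per replaced row, and initialization takes time $N\lambda^{O(d)}$. ∎

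*Proof of Theorem 1.2.* Use Lemma A.1 in place of Lemmas 3.5 and 3.6 in Sections 3.2.2 and 3.2.3. Since $\lambda=\operatorname{plog}$, the amortized update time is $(\varepsilon^{-1}\log n)^{O(1/\alpha)}$. The size bound follows from $q^{1/d}d\log\lambda=O(\log^\alpha n\,\log(2/\varepsilon))$. ∎
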